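\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\htop}{h_{\rm top}}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newtheorem*{theoremd}{Theorem D}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}

\begin{document}
\title[Equilibrium measures for all H\'enon maps]{Equilibrium measures for all H\'enon maps and smooth surface diffeomorphisms: a sharp entropy bound for phase transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish a thermodynamic formalism for the geometric potentials $-t\log J^u$ on every homoclinic class of every H\'enon map and every $C^\infty$ diffeomorphism of a closed surface. On an explicit interval of $t$, the equilibrium measure exists, is unique and is exponentially mixing up to a period, and the pressure is real analytic. The interval extends past the zero of the pressure for as long as the entropy stays above a threshold, which is $O(1/|\log b|)$ for H\'enon maps with small Jacobian $b$. An example shows that the threshold is sharp. As a consequence, an SRB measure is exponentially mixing up to a period whenever the Lyapunov exponents of the related periodic orbits stay above the same threshold.
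\end{abstract}
\maketitle

\section{Introduction}
Much of the geometry and statistics of a uniformly hyperbolic set is encoded in one real analytic function, the pressure of the potentials $\varphi_t=-t\log J^u$, where $J^u$ is the unstable Jacobian. One would like to know how much of this survives when stable and unstable manifolds become tangent. The basic test case is the H\'enon family
$$f_{a,b}\colon(x,y)\mapsto(1-ax^2+\sqrt b\,y,\pm\sqrt b\,x),\qquad a\neq0,\ b>0.$$

For small $b$, Senti and Takahasi \cite{ST} treated the first bifurcation parameter, at which the horseshoe acquires a single orbit of tangency. They proved the existence and uniqueness of equilibrium measures for $t$ in a large interval (see also \cite{Tak}). They pointed out that for the strange attractors of Benedicks and Carleson \cite{BC} even the existence was unknown for $t\ne0,1$. The problem for these attractors is recorded in \cite{Ber} as a question of Pesin, Senti and Zhang. In dimension one there is a general answer: for transitive multimodal maps satisfying the usual regularity assumptions, the pressure is real analytic on an interval and linear outside it \cite{PRL}. Thus every phase transition leads to a phase of zero entropy. In this paper we prove a two-dimensional counterpart, with no selection of parameters and no hypothesis on the tangencies.

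Let $f$ be a H\'enon map or a $C^\infty$ diffeomorphism of a closed surface. Let $O$ be a periodic saddle orbit with a transverse homoclinic point, and $H$ its \emph{homoclinic class}, the closure of the set of all such points. Let $\mathcal M(H)$ be the space of invariant Borel probability measures on $H$. For $\mu\in\mathcal M(H)$ write $h(\mu)$ for the entropy and $\lambda^u(\mu)\geq\lambda^s(\mu)$ for the integrated Lyapunov exponents. As $H$ contains no sink or source, $\lambda^u(\mu)\geq0\geq\lambda^s(\mu)$. Put
$$F_t(\mu)=h(\mu)-t\lambda^u(\mu),\qquad P(t)=\sup\{F_t(\mu)\colon\mu\in\mathcal M(H)\}.$$
A measure attaining the supremum is an \emph{equilibrium measure for $\varphi_t$}.

Let $\htop=P(0)>0$ and $\lambda_M=\sup_{\mathcal M(H)}\lambda^u$. Let $d^s\leq1$ be the supremum of the stable dimensions $h(\mu)/|\lambda^s(\mu)|$ of the ergodic measures on $H$ with positive entropy. Our threshold $h_*$ is defined by
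\begin{equation}\label{hstar}
\frac1{h_*}=\frac1{\htop}+\frac1{d^s\lambda_M}.
\end{equation}
The function $P$ is convex. Hence $e(t)=P(t)-tP'(t+)$ is non-increasing for $t>0$. Where $P$ is differentiable, $e(t)$ is the entropy of any equilibrium measure. Let $t^u\in(0,1]$ be the first zero of $P$, and set
$$t_-=\inf\{t<0\colon P(t)>-t\lambda_M\},\qquad
t_+=\sup\big(\{t^u\}\cup\{t>0\colon e(t)>h_*\}\big).$$
Then $-\infty\leq t_-<0<t^u\leq t_+\leq\infty$. We call an ergodic measure \emph{exponentially mixing up to a period} if, for some $p\geq1$, its ergodic components for $f^p$ have exponential decay of correlations for H\"older observables.

\begin{theorema}
For every $t\in(t_-,t_+)$ there exists a unique equilibrium measure $\mu_t\in\mathcal M(H)$ for $\varphi_t$. It is exponentially mixing up to a period and satisfies the central limit theorem for H\"older observables. The pressure $P$ is real analytic on $(t_-,t_+)$.
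\end{theorema}

For $t\leq t_-$ one has $P(t)=-t\lambda_M$. If $\inf\lambda^u=0$, then $P$ vanishes on $[t^u,\infty)$, and Theorem A accounts for the whole pressure function. In general it says that \emph{every phase transition leads to a phase of entropy at most $h_*$}. If $t^u<t_+$, then $\mu_{t^u}$ is the unique ergodic measure on $H$ of maximal unstable dimension $h/\lambda^u$.

Dissipation makes $d^s$ small, and hence $h_*$ too. The next theorem quantifies this and passes from a single class to the whole non-wandering set. In it we put $\lambda^u=0$ on sinks, and
$$h_b=\frac{\log2\,\log7}{\log(14/b)}.$$

\begin{theoremb}
Let $0<|a|\leq3$ and $0<b\leq1$. Every homoclinic class of $f_{a,b}$ satisfies $h_*\leq h_b$. Let $\Lambda$ be the non-wandering set, or the maximal invariant set of a bounded trapping region, and suppose it has positive entropy. Define $P$ and $t_\pm$ with $\Lambda$, $h_b$ in place of $H$, $h_*$. Then, for every $t\in(t_-,t_+)$:
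\begin{itemize}
\item[(1)] the ergodic equilibrium measures for $\varphi_t$ form a nonempty finite set, and each is exponentially mixing up to a period;
\item[(2)] near $t$, $P$ is the maximum of finitely many real analytic functions;
\item[(3)] if $\Lambda$ is transitive, the equilibrium measure is unique and $P$ is real analytic near $t$.
\end{itemize}
\end{theoremb}

For a transitive H\'enon attractor with an SRB measure, the interval in Theorem B contains $(t_-,1)$. It extends past $1$ if $\inf\lambda^u>h_b$; a positive lower bound for $\lambda^u$ at Benedicks--Carleson parameters is proved in \cite{Ber}.

We now turn to $t=1$. For S-unimodal maps, a positive lower bound on the exponents of periodic orbits is equivalent to the Collet--Eckmann condition \cite{NS}, and so yields exponential mixing. For H\'enon attractors, exponential mixing was derived in \cite{BY} from the detailed control of critical orbits in \cite{BC}. The following criterion needs no such control.

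\begin{theoremc}
Let $\mu$ be an ergodic SRB measure homoclinically related to $O$, and let $\lambda_{\rm per}$ be the infimum of $\lambda^u$ over the periodic orbits homoclinically related to $O$. If $\lambda_{\rm per}>h_*$, then $\mu$ is exponentially mixing up to a period and satisfies the central limit theorem. This applies in each of the following cases:
\begin{itemize}
\item[(1)] $f=f_{a,b}$ is as in Theorem B, and $\lambda_{\rm per}>h_b$;
\item[(2)] $|\det Df|\leq b\leq1$ on $H$, and $\lambda_{\rm per}>\lambda_M^2/(2\lambda_M+|\log b|)$.
\end{itemize}
\end{theoremc}

For area-preserving maps, (2) reads $\lambda_{\rm per}>\lambda_M/2$.

One might expect Theorem A to hold with $0$ in place of $h_*$, as in dimension one. In fact $h_*$ cannot be replaced by any smaller multiple of itself.

\begin{theoremd}
For every $\delta>0$ there exist a $C^\infty$ diffeomorphism of the sphere, a homoclinic class $H$, and numbers $h_0>(1-\delta)h_*$ and $\lambda_0>0$ such that, for all $t\geq2$, $P(t)=h_0-t\lambda_0$ and $\varphi_t$ has no equilibrium measure on $H$.
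\end{theoremd}

The same example disproves a conjecture of Burguet, Luo and Yang \cite{BLY} on long invariant manifolds (Remark \ref{conj}). We do not know whether such phase transitions occur in the H\'enon family itself.

The closest general results are due to Buzzi, Crovisier and Sarig. By \cite{BCS1}, $H$ carries at most one ergodic equilibrium measure of positive entropy. In \cite{BCS3} they introduced strong positive recurrence, derived its consequences, and verified it for the zero potential. This gives Theorem A for $t$ close to $0$. Luo and Yang \cite{LY} verified it for H\"older potentials of oscillation less than the topological entropy. For the discontinuous potential $\varphi_t$, what must be shown is that $\lambda^u$ does not jump along a sequence of measures maximizing $F_t$. In \cite{BCS2,Bur} the limit of a sequence of measures is split into a hyperbolic part and a neutral part, and the latter contributes neither entropy nor expansion. Our treatment of $t<t^u$ is an application of that idea. It stops working at $t^u$, because a part that contributes nothing is no longer a loss when $P(t)\leq0$. In particular it does not reach SRB measures.

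To go further we split the limit into three parts. In the third, unstable manifolds are short and no entropy is produced. In the first, orbit segments can be concatenated into horseshoes, so that excursions away from it can be compared with genuine invariant measures. In the second, unstable manifolds are long but we cannot close the orbits. We show that all the stable contraction accumulated in the second part must be undone during the third. This bounds its entropy and gives \eqref{hstar}.

The tool is a system of charts which straighten the unstable manifold. Their two sizes may vary exponentially fast along an orbit, unlike those of Pesin charts. The recursions defining the sizes are similar in spirit to those in \cite{CP,Sar}. The entropy estimate is a form of Yomdin's argument \cite{Yom}, with the distortion control used by Burguet \cite{Bur}, and the horseshoes are built following Katok \cite{Kat}.

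Three sections and an appendix follow. Sect.2 recalls general results and reduces the problem to a statement about maximizing sequences. Sect.3 constructs the decomposition. Sect.4 proves the theorems. Computations are collected in the appendix.

\section{Equilibrium measures on homoclinic classes}
By Appendix A3, a H\'enon map can be modified away from its bounded orbits into a $C^\infty$ diffeomorphism of the torus, without changing its homoclinic classes. So we assume that $f$ acts on a closed surface $M$. We extend $h$, $\lambda^u$, $\lambda^s$, $F_t$ by homogeneity to finite invariant measures, and write $|\mu|$ for the total mass. Pointwise exponents are denoted by $\lambda^u(x)$, $\lambda^s(x)$.

\subsection{Homoclinically related measures}
An ergodic measure with $\lambda^s<0<\lambda^u$ is \emph{homoclinically related to $O$} if, for almost every $x$, $W^u(x)$ meets $W^s(O)$ transversely and $W^s(x)$ meets $W^u(O)$ transversely. Let $\mathcal E\subset\mathcal M(H)$ be the set of these measures, and
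$$P_O(t)=\sup\{F_t(\nu)\colon\nu\in\mathcal E\}.$$
By a \emph{horseshoe} we mean a transitive, locally maximal, totally disconnected hyperbolic set, possibly finite, whose periodic orbits are homoclinically related to $O$. We use the following known facts.
\begin{itemize}
\item[(F1)] Every ergodic measure on $H$ with positive entropy belongs to $\mathcal E$. For each $c>0$, finitely many homoclinic classes carry all ergodic measures of $f$ with entropy $\geq c$. Ergodic measures of positive entropy on a transitive compact set are all related to one saddle orbit \cite[Theorems 1, 2 and Sect.6]{BCS1}.
\item[(F2)] On $\mathcal M(H)$, the entropy is upper semi-continuous \cite{New}, and so is $\lambda^u$. The sum $\lambda^u+\lambda^s$ is continuous. Ruelle's inequality gives $h\leq\min\{\lambda^u,|\lambda^s|\}$.
\item[(F3)] For $\nu\in\mathcal E$ and $\delta>0$ there is a horseshoe of topological entropy $>h(\nu)-\delta$, all of whose ergodic measures are $\delta$-close to $\nu$, both weakly and in their exponents (\cite[Theorem S.5.9]{KH}, \cite[Sect.2]{BCS1}).
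\end{itemize}

\subsection{Strong positive recurrence}
A \emph{$(\chi,\alpha)$-Pesin block with constant $k$} is a set of points $x$ along whose orbits there is a splitting $E^s\oplus E^u$ with
$$\max\{\|Df^j|E^s_{f^nx}\|,\|Df^{-j}|E^u_{f^nx}\|\}\leq ke^{-\chi j+\alpha|n|}\qquad(j\geq0,\ n\in\Z).$$
We say $\varphi_t$ is \emph{strongly positively recurrent} (SPR) if there is $\chi>0$ such that for every $\alpha>0$ there are a $(\chi,\alpha)$-Pesin block $B$ and $c>0$ with $\nu(B)>c$ for all $\nu\in\mathcal E$ satisfying $F_t(\nu)>P_O(t)-c$.

\begin{prop}[{\cite[Theorem G]{BCS3}}]\label{spr}
If $\varphi_t$ is SPR, then exactly one $\mu\in\mathcal E$ satisfies $F_t(\mu)=P_O(t)$. It is exponentially mixing up to a period and satisfies the central limit theorem for H\"older observables. Moreover $P_O$ is real analytic near $t$.
\end{prop}

Exponential mixing is stated there for classes of period one. A class of period $p$ splits into $p$ such classes for $f^p$, and these inherit the SPR property.

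Call a sequence $\nu_k\in\mathcal E$ \emph{$t$-maximizing} if $F_t(\nu_k)\to P_O(t)$ and $\nu_k$, $h(\nu_k)$, $\lambda^u(\nu_k)$ converge. We denote the limits by $\mu$, $\bar h$, $\bar\lambda$. The next criterion is the one used in \cite{BCS3} for $t=0$.

\begin{lemma}\label{crit}
Suppose there is $\chi>0$ such that, for every $t$-maximizing sequence, $\bar\lambda=\lambda^u(\mu)$ and almost every ergodic component of $\mu$ has entropy $\geq3\chi$. Then $\varphi_t$ is SPR.
\end{lemma}
\begin{proof}
Fix $\alpha>0$. Let $X_N$ be the set of points at which $\|Df^{jN}|E^s\|$ and $\|Df^{-jN}|E^u\|$ are at most $e^{-\chi jN}$ for all $j\geq0$. By \cite[Proposition 2.21]{BCS3} there is $C$, independent of $N$, and for each $N$ a $(\chi,\alpha)$-Pesin block $B$ with $\nu(M\setminus B)\leq C\nu(M\setminus X_N)$ for all invariant $\nu$.

Let $B_k$ be the largest $(\chi,\alpha)$-Pesin block with constant $k$. If the SPR condition fails for $\alpha$, there is a $t$-maximizing sequence with $\nu_k(B_k)\leq1/2$. We may assume that the lifts of $\nu_k$ to the projective tangent bundle by $E^u$ converge to a measure $\mu^u$. Then $\int\log\|Df|E\|d\mu^u=\lambda^u(\mu)$. So for $\mu^u$-a.e. $(x,E)$ the exponent along $E$ is $\lambda^u(x)\geq3\chi$. Given $\delta>0$, the continuous function
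$$\max\{0,\,2\chi+N^{-1}\log\|Df^{-N}|E\|\}$$
therefore has $\mu^u$-integral less than $\delta\chi$ for large $N$. For fixed such $N$ and large $k$, the maximal ergodic inequality for $f^{-N}$ shows that the condition on $E^u$ in the definition of $X_N$ fails on a set of $\nu_k$-measure at most $\delta$. Since $\lambda^s(\nu_k)\to\lambda^s(\mu)$, the same holds for $E^s$. Thus one block $B$ satisfies $\nu_k(B)\geq1-2C\delta$ for all large $k$. For small $\delta$ this is a contradiction.
\end{proof}

\section{Construction of the decomposition}
\subsection{The decomposition}
Fix $\ep>0$. An \emph{$\ep$-horseshoe} is a horseshoe all of whose invariant probability measures satisfy $\lambda^u>\ep$ and $\lambda^s<-\ep$. This section is devoted to the following statement.

\begin{prop}\label{dec}
Let $\nu_k$ be ergodic measures on $\ep$-horseshoes, with $\nu_k\to\mu$, $h(\nu_k)\to\bar h$ and $\lambda^u(\nu_k)\to\bar\lambda$. Then $\mu=\mu_1+\mu_2+\mu_3$, where the $\mu_i$ are invariant measures, possibly zero, with the following properties:
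\begin{itemize}
\item[(P1)] {\rm(Expansion)} $\bar\lambda\geq\lambda^u(\mu_1)+\lambda^u(\mu_2)$;
\item[(P2)] {\rm(Balance)} $|\lambda^s(\mu_2)|\leq\lambda_M|\mu_3|+\ep$;
\item[(P3)] {\rm(Entropy)} $\bar h\leq h(\mu_1)+h(\mu_2)+4\ep$;
\item[(P4)] {\rm(Closing)} almost every ergodic component $\nu$ of $\mu_1$ satisfies $F_s(\nu)\leq P_O(s)$ for all $s\geq0$;
\item[(P5)] {\rm(Excursions)} $\bar h-s\bar\lambda\leq F_s(\mu_1)+(1-|\mu_1|)P_O(s)+6\ep$ for all $s\geq0$.
\end{itemize}
\end{prop}

Embed $M$ in some $\R^d$ and use the induced metric. Distances are measured in $\R^d$, and $|W|$ is the length of an arc $W$. Extend $f$ and $f^{-1}$ to compactly supported smooth maps of $\R^d$, let $A\geq2$ bound their first derivatives, and fix an integer $r\geq3$ with
\begin{equation}\label{r}
A^{2/(r-1)}\leq e^{\ep}.
\end{equation}
In this section and in A1, A2, the letters $C$, $c$ denote positive constants depending only on $f$ and $\ep$. It is essential that they do not depend on the horseshoe.

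\subsection{Two scales}
Let $x$ belong to an $\ep$-horseshoe $K$. Write $J_n(x)=\|D_xf^n|E^u_x\|$ and $J=J_1$. Let $\gamma_x$ parametrize $W^u(x)$ by arc length, with $\gamma_x(0)=x$ and the orientation chosen by a fixed Borel rule. Let $\varrho(x)$ be the largest $\varrho\in(0,1]$ such that
$$|\gamma_x^{(j)}|\leq\varrho^{1-j}\quad\text{on }[-\varrho,\varrho]\quad\text{for }2\leq j\leq r.$$

\begin{lemma}\label{scale}
Let $B\geq1$ and let $\tau\colon[-1,1]\to W^u(x)$ satisfy $\tau(0)=x$, $0<w=|\tau'(0)|\leq B$, and $|\tau^{(j)}|\leq Bw$ for $1\leq j\leq r$. Then $\varrho(x)\geq c_Bw$, where $c_B>0$ depends only on $B$ and $r$.
\end{lemma}
\begin{proof}
The curve $(\tau-x)/w$ has derivatives bounded by $B$, and speed at least $1/2$ on $[-1/(2B),1/(2B)]$. So its arc length parametrization has derivatives up to order $r$ bounded in terms of $B$ and $r$ on $[-1/(4B),1/(4B)]$. Scaling back gives the claim.
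\end{proof}

Taking $\tau(u)=f\gamma_x(\varrho(x)u)$ gives $\varrho(fx)\geq c\varrho(x)$. The first scale is
$$R(x)=\inf_{n\geq0}e^{-\ep n}J_n(f^{-n}x)\varrho(f^{-n}x)\leq\varrho(x).$$
On $K$, $\varrho$ is bounded away from zero and $e^{-\ep n}J_n\to\infty$ uniformly. Hence $\inf_KR>0$. By definition,
\begin{equation}\label{R}
R(fx)=\min\{\varrho(fx),\,e^{-\ep}J(x)R(x)\}.
\end{equation}
It follows that $\Delta=\log R\circ f-\log R$ satisfies $-C\leq\Delta\leq\log J-\ep$. Measured in units of $R$, the rates along and across the unstable manifold are
$$\ell=Je^{-\Delta}\geq e^{\ep}\qquad\text{and}\qquad\kappa=|\det Df|\,J^{-1}e^{-\Delta}.$$

The second scale records the largest future growth in the transverse direction:
$$Q(x)=\sup_{n\geq0}\sum_{i=0}^{n-1}(\log\kappa(f^ix)+\ep).$$
It is bounded on $K$, because $\log R$ is bounded on $K$ and $\lambda^s<-\ep$ for all measures on $K$. We have $Q=\max\{0,\log\kappa+\ep+Q\circ f\}$. Thus $q=Q-Q\circ f$ satisfies
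\begin{equation}\label{Q}
|q|\leq C,\qquad q\geq\log\kappa+\ep,\quad\text{with equality where }Q>0.
\end{equation}
Both $R$ and $Q$ are Borel on $K$, and their values at $x$ do not depend on $K$.

\subsection{Charts and a closing lemma}
Let $\mathbf n_x$ be a unit normal field along $\gamma_x$ in $M$, again chosen by a Borel rule. For small $\eta>0$ define
\begin{align*}
\Psi_x(u,v)&=\exp_{\gamma_x(R(x)u)}\big(R(x)v\,\mathbf n_x(R(x)u)\big),\\
\Phi_x(u,v)&=\Psi_x(\eta u,\eta^2e^{-Q(x)}v).
\end{align*}
The next lemma, proved in Appendix A1, says that $f$ is uniformly hyperbolic in these charts.

\begin{lemma}\label{chart}
For all sufficiently small $\eta$, uniformly in $x$ and $K$, $\Phi_x$ is an embedding of $[-c/\eta,c/\eta]^2$. On $[-1,1]^2$, the map $\Phi_{fx}^{-1}\circ f\circ\Phi_x$ is $C\eta$-close in the $C^1$ norm to a linear map ${\rm diag}(\pm\ell(x),\pm\kappa(x)e^{-q(x)})$.
\end{lemma}

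Note that $e^\ep\leq\ell\leq C$ and $c\leq\kappa e^{-q}\leq e^{-\ep}$. For $L>1$ let $G_L$ be the set of points, in all $\ep$-horseshoes, at which $R>1/L$ and $Q<L$.

\begin{lemma}\label{closing}
Given $s\geq0$, $L>1$ and $\rho,\delta>0$, there is $C_0$ with the following property. For every ergodic measure on an $\ep$-horseshoe there is a set $K'$ of full measure such that, for all $n\geq1$ and every $(n,\rho)$-separated set $S\subset K'\cap G_L\cap f^{-n}G_L$,
$$\sum_{x\in S}J_n(x)^{-s}\leq C_0e^{n(P_O(s)+\delta)}.$$
\end{lemma}
\begin{proof}
Fix $\eta$ small in terms of $\ep,s,\rho,\delta$. In particular, let the sets $\Phi_x([-1,1]^2)$ have diameter less than $\rho/3$. The charts $\Phi_x$, $x\in G_L$, and their inverses are uniformly bounded in $C^2$. So these charts form a relatively compact family of $C^1$ embeddings. We can therefore divide $G_L$ into finitely many cells, Borel on each horseshoe, so that the following holds: if $fx$ and $y$ lie in the same cell, then Lemma \ref{chart} is valid for $\Phi_y^{-1}\circ f\circ\Phi_x$, with $2C\eta$ in place of $C\eta$.

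For each ordered pair of cells $(U,U')$ fix, if they exist, a point $z\in U'$ and an integer $m\geq1$ with $f^mz\in U$. These finitely many choices are independent of the measure. Let $K'$ be the set of points which return infinitely often to every cell they visit. It suffices to treat a nonempty $S\subset K'\cap U\cap f^{-n}U'$, and in this case $z$ and $m$ exist.

To each $(x_j)\in S^{\Z}$ associate the pseudo-orbit
$$\ldots,\ x_j,\ldots,f^{n-1}x_j,\ z,\ldots,f^{m-1}z,\ x_{j+1},\ldots$$
In the corresponding charts, $f$ is a sequence of $C^1$-small perturbations of uniformly hyperbolic diagonal maps. By the Hadamard--Perron theorem \cite[Sect.6.2]{KH}, exactly one orbit stays in the squares $[-1,1]^2$ of all these charts, and it depends continuously on $(x_j)$. Its local unstable and stable manifolds are graphs across the squares, $C^1$-close to the axes. At each step its unstable derivative in the charts is at most $e^{C\eta}\ell$.

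The orbit of $z$ has the same description in its own charts. So in the chart $\Phi_z$ the new local manifolds cross those of $z$ transversely. Since $z$ lies in a horseshoe, $W^u(O)$ and $W^s(O)$ accumulate in $C^1$ on the local manifolds of $z$. Hence every ergodic measure carried by the new orbits belongs to $\mathcal E$.

As $S$ is separated, different sequences give different initial points. We have thus embedded the shift on $S^\Z$ into $f^{n+m}$. Take the Bernoulli measure with weights $p_x$ proportional to $J_n(x)^{-s}$, and let $\nu\in\mathcal E$ be the average of its first $n+m$ images under $f$. The product of $\ell$ along $x,\ldots,f^{n-1}x$ is $J_n(x)R(x)/R(f^nx)\leq LJ_n(x)$. Therefore
\begin{align*}
(n+m)P_O(s)\geq(n+m)F_s(\nu)&\geq\sum_{x\in S}p_x\log\frac{J_n(x)^{-s}}{p_x}-Cs\eta n-C_1\\
&=\log\sum_{x\in S}J_n(x)^{-s}-Cs\eta n-C_1,
\end{align*}
where $C_1$ depends only on $f,\ep,s,L,m$. Since $Cs\eta\leq\delta$, the lemma follows.
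\end{proof}

\subsection{Entropy at small scales}
Call a subset $Z$ of an $\ep$-horseshoe \emph{short} if it lies in an unstable arc $W$ with $|W|\leq R(x)/4$ for all $x\in Z$. Subsets of short sets are short. The next lemma is proved in Appendix A2.

\begin{lemma}\label{yomdin}
For every large $N$ there is $\rho>0$, independent of the horseshoe, such that the following holds. If $Z$ is short, and either ${\rm diam}\,Z\leq\rho$ or $R\leq\rho$ on $Z$, then $f^NZ$ is a union of at most $e^{3\ep N}$ short sets.
\end{lemma}

A set of diameter $\leq\rho$ meets at most $D$ cubes of a cubical grid in $\R^d$ whose cubes have diameter $\rho$, where $D$ depends only on $d$. Fix a large $N$ with $\log(D+1)\leq\ep N$, and the corresponding $\rho$. The next lemma says that the times at which $R\leq\rho$ can be ignored in computing entropy.

\begin{lemma}\label{entropy}
Let $\nu$ be an ergodic measure on an $\ep$-horseshoe $K$, and $\mathcal Z$ a countable partition of finite entropy. Suppose that, off a null set, each atom of $\bigvee_{n\in\Z}f^n\mathcal Z$ meets $\{R>\rho\}$ in a set of diameter $\leq\rho$. Then $h(\nu)\leq h_\nu(f,\mathcal Z)+4\ep$.
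\end{lemma}
\begin{proof}
Let $\mathcal A$ be the partition of $K$ formed by $\{R\leq\rho\}$ and the intersections of $\{R>\rho\}$ with the cubes. Put $\mathcal A^n=\bigvee_{i=0}^{n-1}f^{-iN}\mathcal A$. Take a partition $\mathcal Q$ of $K$ into small clopen sets and put $\xi=\bigvee_{i\geq0}f^i\mathcal Q$. If $\mathcal Q$ is fine enough, it is a generator and the atoms of $\xi$ are short. By uniform backward contraction, an unstable arc of length $\leq1$ meets at most $C_K$ atoms of $\xi$, for some $C_K<\infty$.

By $n$ applications of Lemma \ref{yomdin}, the $f^{nN}$-image of an atom of $\xi\vee\mathcal A^n$ is a union of at most $e^{3\ep Nn}$ short sets. Hence
$$nNh(\nu)=H_\nu(f^{-nN}\xi\,|\,\xi)\leq H_\nu(\mathcal A^n)+3\ep Nn+\log C_K,$$
and so $Nh(\nu)\leq h_\nu(f^N,\mathcal A)+3\ep N$. Each atom of $\bigvee_nf^n\mathcal Z$ meets at most $D+1$ atoms of $\mathcal A$. Therefore $h_\nu(f^N,\mathcal A)\leq Nh_\nu(f,\mathcal Z)+\log(D+1)$.
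\end{proof}

\subsection{Definition of the three parts, and proofs of (P1), (P2)}
Record at each point $x$ the data $(x,E^u_x,R(x),Q(x),\Delta(x),q(x))$. They lie in the compact space
$$Y=\mathbb P(T_HM)\times[0,1]\times[0,\infty]\times[-C,C]^2.$$
Recording them along the whole orbit identifies $\nu_k$ with a measure $\hat\nu_k$ on $Y^\Z$, invariant under the shift $\sigma$. Passing to a subsequence, we assume $\hat\nu_k\to\hat\mu$.

Let $\pi\colon Y^\Z\to H$ give the base point at time zero, and regard $R,Q,\Delta,q$ as coordinates at time zero. Let $J$ be the norm of $Df$ on the recorded line, and define $\kappa$ by the same formula as before. All these functions are now continuous. The following closed conditions pass to the support of $\hat\mu$: the recorded lines are mapped to one another by $Df$; $R\circ\sigma=e^\Delta R$; $Q=q+Q\circ\sigma$; $\Delta\leq\log J-\ep$; and \eqref{Q}. In addition,
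$$\pi_*\hat\mu=\mu,\qquad\int\log J\,d\hat\mu=\bar\lambda,\qquad\int\Delta\,d\hat\mu=\int q\,d\hat\mu=0.$$
Split the support of $\hat\mu$ into the invariant sets
$$\Gamma_1=\{R>0,\ Q<\infty\},\quad\Gamma_2=\{R>0,\ Q=\infty\},\quad\Gamma_3=\{R=0\},$$
and define $\mu_i=\pi_*(\hat\mu|_{\Gamma_i})$. In the rest of this subsection, integrals are taken with respect to $\hat\mu$.

On $\{R>0\}$, the bounded function $\Delta$ is the coboundary of the finite function $\log R$. By recurrence, its Birkhoff average vanishes a.e. there. The same holds for $q$ on $\{Q<\infty\}$. Consequently
\begin{equation}\label{zero}
\int_{\Gamma_3}\Delta=0\qquad\text{and}\qquad\int_{\{Q=\infty\}}q=0.
\end{equation}
The Birkhoff averages of $\log J$ and $\log|\det Df|-\log J$ are a.e. the two Lyapunov exponents of the base point, in some order. Both are at most $\lambda_M$. On $\{R>0\}$ the first is at least $\ep$, so there it equals $\lambda^u$, and the average of $\log\kappa$ equals $\lambda^s$.
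\medskip

\noindent{\it Proof of (P1).} By \eqref{zero}, $\bar\lambda-\lambda^u(\mu_1)-\lambda^u(\mu_2)=\int_{\Gamma_3}\log J\geq\int_{\Gamma_3}\Delta=0$.\qed
\medskip

\noindent{\it Proof of (P2).} Let $\Gamma'=\Gamma_3\cap\{Q=\infty\}$ and $\Gamma''=\Gamma_3\setminus\Gamma'$. By \eqref{Q} and \eqref{zero},
$$0=\int_{\Gamma_2\cup\Gamma'}(\log\kappa+\ep)\leq\lambda^s(\mu_2)+\int_{\Gamma'}\log\kappa+\ep.$$
Since $-\int_{\Gamma'}\Delta=\int_{\Gamma''}\Delta\leq\int_{\Gamma''}\log J$, we have
$$\int_{\Gamma'}\log\kappa\leq\int_{\Gamma'}(\log|\det Df|-\log J)+\int_{\Gamma''}\log J\leq\lambda_M|\mu_3|.$$
These two estimates give (P2).\qed

\subsection{Proofs of (P3), (P4)}
Fix a finite partition $\mathcal P$ of $M$ of diameter $\leq\rho$ with $\mu$-null boundaries, and pull it back by $\pi$. Recall that $\limsup_kh_{\hat\nu_k}(\sigma,\mathcal Z)\leq h_{\hat\mu}(\sigma,\mathcal Z)$ for every finite partition $\mathcal Z$ with $\hat\mu$-null boundaries.
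\medskip

\noindent{\it Proof of (P3).} Take $0<\rho'<\rho$ with $\hat\mu\{R=\rho'\}=0$. Let $\mathcal Z$ consist of $\{R\leq\rho'\}$ and the restriction of $\mathcal P$ to its complement. Lemma \ref{entropy} gives $\bar h\leq h_{\hat\mu}(\sigma,\mathcal Z)+4\ep$. The partition $\mathcal Z$ is trivial on $\Gamma_3$. The contribution of $\Gamma_1\cup\Gamma_2$ is at most $h(\mu_1)+h(\mu_2)$ plus the entropy, on this set, of the partition into $\{R\leq\rho'\}$ and its complement. The last term tends to $0$ as $\rho'\to0$.\qed
\medskip

\noindent{\it Proof of (P4).} Let $V_L=\{R>1/L,\ Q<L\}$, an open subset of $Y^\Z$. Applied to single points, Lemma \ref{closing} gives
$$-s\sum_{i=0}^{n-1}\log J\circ\sigma^i\leq\log C_0+n(P_O(s)+\delta)\quad\text{$\hat\nu_k$-a.e. on }V_L\cap\sigma^{-n}V_L.$$
The subset on which this fails is open, so it is also $\hat\mu$-null. Use recurrence to $V_L$, and let $\delta\to0$, $L\to\infty$. We get $-s\lambda^u(x)\leq P_O(s)$ for $\mu_1$-a.e. $x$, first for rational $s\geq0$ and then for all $s\geq0$. This settles the components of zero entropy. The others belong to $\mathcal E$ by (F1).\qed

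\subsection{Proof of (P5)}
If $\mu_1=0$, then (P5) follows from $\nu_k\in\mathcal E$. Otherwise take a large $L$ such that $V=V_L$ has positive $\hat\mu$-measure and $\hat\mu$-null boundary. For large $k$, $\hat\nu_k$-almost every orbit visits $V$ infinitely often in both directions.

An \emph{excursion} is a time interval $[i,j)$ between consecutive visits to $V$, where we allow $i=-\infty$ and $j=\infty$. For $m\geq2$ let $T_m\subset Y^\Z$ be the set of sequences for which time $0$ lies in an excursion of length $>m$. It is determined by the visits to $V$ during $[-m,m]$, so its boundary is $\hat\mu$-null. As $m\to\infty$ it decreases, modulo $\hat\mu$, to the complement of $\Gamma_{1,L}=\bigcup_n\sigma^nV$. Below, $o_m(1)$ tends to $0$ as $m\to\infty$, uniformly in $k$.

Let $\mathcal Z_1$ consist of $T_m$ and the restriction of $\mathcal P$ to its complement. It is trivial outside $\Gamma_{1,L}$, and $\Gamma_{1,L}\subset\Gamma_1$ modulo $\hat\mu$. As in the proof of (P3),
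\begin{equation}\label{Z1}
\limsup_{k\to\infty}h_{\hat\nu_k}(\sigma,\mathcal Z_1)\leq h(\mu_1)+o_m(1).
\end{equation}

We now code the long excursions of $\nu_k$. For $n>m$ let $U_n$ be the set of points of $K'\cap G_L$ with first return time $n$ to $G_L$. Here $K'$ is given by Lemma \ref{closing}, applied with $\rho/2$ and $\delta=\ep$. Choose $x\in U_n$ with $J_n(x)\leq2\inf_{U_n}J_n$, and let $Z_x$ be the part of $U_n$ in the closed $(n,\rho/2)$-Bowen ball of $x$. Remove $Z_x$ and repeat with what is left. The chosen points form an $(n,\rho/2)$-separated set $S_n$, so the process stops. The sets $Z_x$ partition $U_n$, and $J_n(x)\leq2J_n$ on $Z_x$.

Let $\mathcal Z_2$ consist of all $Z_x$, $x\in S_n$, $n>m$, and the complement of their union $U$. Kac's formula gives $\nu_k(U)\leq1/m$. By Lemma \ref{closing} there is $C_1$, independent of $k$ and $m$, such that the numbers
$$p_x=C_1^{-1}e^{-n(P_O(s)+2\ep)}J_n(x)^{-s}\qquad(x\in S_n,\ n>m)$$
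have sum at most $1$. Jensen's inequality and Kac's formula then yield
\begin{equation}\label{Z2}
\begin{split}
H_{\nu_k}(\mathcal Z_2)&\leq H_{\nu_k}(\{U,U^c\})-\sum_x\nu_k(Z_x)\log p_x\\
&\leq(P_O(s)+2\ep)\hat\nu_k(T_m)+s\int_{T_m}\log J\,d\hat\nu_k+o_m(1).
\end{split}
\end{equation}

The full $\mathcal Z_1\vee\mathcal Z_2$-name of a typical point determines its position within $\rho$. Indeed, $\mathcal Z_1$ does so outside the long excursions, and $\mathcal Z_2$ does so during them. So Lemma \ref{entropy} applies. Add \eqref{Z1} and \eqref{Z2}, and let $k$, $m$, $L$ tend to infinity in this order. We obtain
$$\bar h\leq h(\mu_1)+(1-|\mu_1|)(P_O(s)+2\ep)+s\int_{\Gamma_2\cup\Gamma_3}\log J\,d\hat\mu+4\ep.$$
The integral equals $\bar\lambda-\lambda^u(\mu_1)$. This proves (P5), and with it Proposition \ref{dec}.\qed

\section{Proofs of the theorems}
In Sect.\ref{max} we verify the SPR property. Theorems A, B and C are deduced from it in the next three subsections, and the example for Theorem D is built in Sect.\ref{example}.

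\subsection{Maximizing sequences}\label{max}
\begin{prop}\label{main}
The potential $\varphi_t$ is SPR in each of the following cases:
\begin{itemize}
\item[(I)] $P_O(t)>\max\{0,-t\lambda_M\}$;
\item[(II)] $t>0$, and $\theta:=\dfrac{sP_O(t)-tP_O(s)}{s-t}>h_*$ for some $s>t$.
\end{itemize}
\end{prop}
\begin{proof}
We check the hypothesis of Lemma \ref{crit}. For a $t$-maximizing sequence, $\bar h-t\bar\lambda=P_O(t)$ and $\bar h-t'\bar\lambda\leq P_O(t')$ for every $t'$. In both cases this gives $\bar h>0$.

By (F3) we may replace $\nu_k$ by measures of maximal entropy of horseshoes. This keeps $\mu$ and $\bar\lambda$ and does not decrease $\bar h$. It cannot increase $\bar h$, because $F_t\leq P_O(t)$ on $\mathcal E$. By Ruelle's inequality we may assume that the horseshoes are $\ep$-horseshoes for all $\ep<\bar h/2$. So Proposition \ref{dec} applies for every small $\ep$. Recall also that $\bar h\leq h(\mu)$ and $\bar\lambda\leq\lambda^u(\mu)$ by (F2).
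\medskip

\noindent{\bf Case I.} By (F1) and the hypothesis, $F_t\leq P_O(t)$ on all of $\mathcal M(H)$. If $t<0$, then
$$P_O(t)=\bar h-t\bar\lambda\leq h(\mu)-t\lambda^u(\mu)\leq P_O(t),$$
which forces $\bar\lambda=\lambda^u(\mu)$. If $t\geq0$, then (P1) and (P3) give
$$P_O(t)\leq F_t(\mu_1+\mu_2)+4\ep\leq(1-|\mu_3|)P_O(t)+4\ep.$$
So $|\mu_3|\to0$ as $\ep\to0$. Since $\bar\lambda\geq\lambda^u(\mu)-\lambda_M|\mu_3|$ by (P1), again $\bar\lambda=\lambda^u(\mu)$.

For either sign of $t$ we get $F_t(\mu)\geq P_O(t)$. Almost every ergodic component $\nu$ of $\mu$ therefore satisfies $F_t(\nu)=P_O(t)$, and so $h(\nu)\geq P_O(t)-\max\{0,-t\lambda_M\}>0$.
\medskip

\noindent{\bf Case II.} Put $\beta=|\mu_2|+|\mu_3|$, $h'=\bar h-h(\mu_1)$ and $\lambda'=\bar\lambda-\lambda^u(\mu_1)$. By (P4) and (P5),
$$h'-t\lambda'\geq\beta P_O(t)\qquad\text{and}\qquad h'-s\lambda'\leq\beta P_O(s)+6\ep.$$
Eliminating $\lambda'$ gives
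\begin{equation}\label{lower}
h'\geq\beta\theta-\frac{6t\ep}{s-t}.
\end{equation}
On the other hand, $h(\mu_2)\leq\htop|\mu_2|$, and by (P2),
$$h(\mu_2)\leq d^s|\lambda^s(\mu_2)|\leq d^s(\lambda_M|\mu_3|+\ep).$$
Divide these two inequalities by $\htop$ and $d^s\lambda_M$ respectively, and add them. We get $h(\mu_2)/h_*\leq\beta+\ep/\lambda_M$. As $h_*\leq\lambda_M$, (P3) yields
\begin{equation}\label{upper}
h'\leq\beta h_*+5\ep.
\end{equation}
Since $\theta>h_*$, \eqref{lower} and \eqref{upper} show that $\beta\to0$ as $\ep\to0$.

Now (P1) gives $\bar\lambda=\lambda^u(\mu)$, and so $F_t(\mu)\geq P_O(t)$. Because $|\mu_1|\to1$, (P4) shows that almost every ergodic component $\nu$ of $\mu$ satisfies $F_t(\nu)\leq P_O(t)$ and $F_s(\nu)\leq P_O(s)$. The first of these must be an equality almost surely. Eliminating $\lambda^u(\nu)$, we obtain $h(\nu)\geq\theta>0$.
\end{proof}

\subsection{Existence, uniqueness and analyticity}
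\noindent{\it Proof of Theorem A.} Let $t\in(t_-,t_+)$. Every supporting line of $P$ at $t$ takes a positive value at $0$. For $t<t^u$ this follows from $P(t)>\max\{0,-t\lambda_M\}$, since the slope lies in $[-\lambda_M,0]$. For $t\geq t^u$ the value is at least $e(t)>h_*$. If $F_t(\nu_k)\to P(t)$, then every limit of the lines $t'\mapsto F_{t'}(\nu_k)$ supports $P$ at $t$. Hence there is $c>0$ with
\begin{equation}\label{gap}
\sup\{F_t(\nu)\colon h(\nu)\leq c\}<P(t),
\end{equation}
and by continuity this persists near $t$. By (F1), $P=P_O$ near $t$, and almost every ergodic component of an equilibrium measure lies in $\mathcal E$. If $t<t^u$, then (I) holds. If $t\geq t^u$, then (II) holds, because $\theta\to e(t)$ as $s\downarrow t$. Propositions \ref{main} and \ref{spr} give the theorem.\qed

\subsection{The H\'enon family}
Suppose $|\det Df|\leq b\leq1$ on $H$. Then $|\lambda^s(\nu)|\geq\lambda^u(\nu)+|\log b|\geq h(\nu)+|\log b|$ for all $\nu\in\mathcal M(H)$. So $d^s\leq\htop/(\htop+|\log b|)$, and
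\begin{equation}\label{diss}
h_*\leq\frac{\htop\lambda_M}{\htop+\lambda_M+|\log b|}.
\end{equation}
The right-hand side increases with $\htop$ and with $\lambda_M$.
\medskip

\noindent{\it Proof of Theorem B.} The first coordinates of an orbit satisfy $x_{n+1}=1-ax_n^2\pm bx_{n-1}$. If $m=\sup|x_n|$ is finite, then $|a|m^2\leq1+2m$, and so $|a|m\leq1+\sqrt{1+|a|}\leq3$. Thus $\|Df\|\leq7$ along bounded orbits, and $\lambda_M\leq\log7$. Also $\htop\leq\log2$ by \cite{FM}. So \eqref{diss} gives $h_*\leq h_b$.

The set $\Lambda$ contains the homoclinic class of each of its ergodic measures of positive entropy. For the non-wandering set this is clear. In the other case, by (F3) a related periodic orbit meets the trapping region, so that it lies in $\Lambda$ together with its unstable manifold.

The proof of \eqref{gap} applies to $\Lambda$. By (F1), near $t$ the function $P$ is the maximum of the pressures of finitely many homoclinic classes, and we may keep only those whose pressure at $t$ equals $P(t)$. They carry all ergodic equilibrium measures. For each such class, a supporting line of its pressure at $t$ also supports $P$, and its $\lambda_M$ is at most that of $\Lambda$. Hence $t$ belongs to the interval $(t_-,t_+)$ of that class, and Theorem A gives (1) and (2). If $\Lambda$ is transitive, there is only one such class by (F1). This gives (3).\qed

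\subsection{Statistical properties of SRB measures}
\noindent{\it Proof of Theorem C.} Pesin's formula and Ruelle's inequality give $P_O(1)=F_1(\mu)=0$. By (F3), every $\nu\in\mathcal E$ has $\lambda^u(\nu)\geq\lambda_{\rm per}$. Hence $P_O(2)\leq-\lambda_{\rm per}$, and (II) holds with $t=1$, $s=2$. The measure in Proposition \ref{spr} is then $\mu$. Case (1) follows from Theorem B, and case (2) from \eqref{diss} and $\htop\leq\lambda_M$.\qed

\subsection{A phase transition at the threshold}\label{example}
\noindent{\it Proof of Theorem D.} We build a topological horseshoe in which one branch makes the unstable lamination of a subhorseshoe tangent, to infinite order, to the stable lamination of another.
\medskip

\noindent{\it The map.} Let $k$ be a large even integer and $\lambda=11k$. Choose affine maps $g_1,\ldots,g_k$ of $\R$, with slopes $(-1)^{i+1}/\lambda$, such that the intervals $g_i([-2,8])$ lie in $[1,2]$ in increasing order with gaps $\geq1/\lambda$. Put $g_{k+i}(x)=g_i(x-2)+2$.

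Fix an odd $C^\infty$ function $\psi$ with $\psi(u)=e^{-1/u}$ for small $u>0$, $\psi'>0$ off $0$, and $\psi'=1$ near infinity. Then $\psi'$ is comparable to $z(1+|\log z|)^2$, where $z=\min\{1,|\psi|\}$. Let $\phi(u)=\lambda^{-1}\psi(B\lambda^2u)$, where $B$ is a large constant independent of $k$. Then $\phi'=O(\lambda)$, and for all integers $j\geq0$,
\begin{equation}\label{phi}
\lambda^{-j-1}\leq|\phi|\leq10\lambda^{-j}\ \Longrightarrow\ 4(j+1)\lambda^{1-j}\leq\phi'\leq C_k(j+1)^2\lambda^{-j},
\end{equation}
where $C_k$ depends only on $k$.

In the square $\Pi=[0,8]^2$ define $2k+1$ area-preserving branches by
\begin{align*}
f(g_i(x),y)&=(x,g_i(y))&&\text{on }V_i=g_i([0,8])\times[0,8],\quad1\leq i\leq2k,\\
f(7+u,y)&=(y+2+\phi(u),7-u)&&\text{on }V_0=\Pi\cap\{0\leq y+2+\phi(u)\leq8\}.
\end{align*}
For large $k$ we have $|u|\leq1/4$ on $V_0$. The vertical strips $V_1,\ldots,V_{2k},V_0$ are mapped onto horizontal strips in the same order, with alternating directions. As in Smale's construction, we join the images by bends outside $\Pi$ and extend $f$ to a $C^\infty$ diffeomorphism of the sphere. We do this so that $\Pi\cap f^{-1}\Pi=\bigcup V_i$, orbits leaving $\Pi$ never return, and the non-wandering points outside $\Pi$ are two sinks and a source. Every sequence in $\{0,\ldots,2k\}^\Z$ is the itinerary of a point of $\Sigma=\bigcap_nf^n\Pi$.
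\medskip

\noindent{\it Blocks.} A \emph{block of order $j$} is a word
$$i_j,\ldots,i_1,\ 0,\ k+i_1,\ldots,k+i_j\qquad(1\leq i_1,\ldots,i_j\leq k).$$
There are $k^j$ of them. In an itinerary, take the largest block centered at each zero. If a zero is the center of blocks of all orders, it is the only zero; such itineraries are null for every invariant measure, and we discard them. The largest blocks are disjoint. So each remaining itinerary splits uniquely into \emph{words}, which are these blocks and the single nonzero letters outside them.

Let $(x_n,y_n)$ be an orbit whose largest block centered at time $0$ has order $j$. By the definition of $g_{k+i}$,
$$\phi(x_0-7)=x_1-y_0-2=\pm\lambda^{-j}(x_{j+1}-y_{-j}-2).$$
Since the block does not extend, the itinerary confines $x_{j+1}$ and $y_{-j}+2$ to intervals at distance at least $1/\lambda$. So \eqref{phi} applies at $x_0-7$, and the sign of $\phi$ there is determined by the itinerary.

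The derivative of $f$ is $\pm{\rm diag}(\lambda,\lambda^{-1})$ on the affine branches and $\left(\begin{smallmatrix}\phi'&1\\-1&0\end{smallmatrix}\right)$ on $V_0$. A vector of absolute slope $\leq1$ at the start of the block reaches $V_0$ with absolute slope $\leq\lambda^{-2j}\leq\phi'/2$, and leaves $V_0$ with absolute slope $\leq2/\phi'\leq\lambda^j$. Thus each word $w$ preserves the cone of slopes in $[-1,1]$. It expands horizontal components in this cone by at least $m_w$, where
$$m_w=\lambda\ \text{ for a single letter},\qquad m_w=2(j+1)\lambda^{j+1}\ \text{ for a block of order }j.$$
For a block, the expansion is also at most $2C_k(j+1)^2\lambda^j$. The symmetric statements hold for $f^{-1}$ and the vertical cone. By the mean value theorem they apply to the difference of two orbits with the same itinerary, so the itinerary determines the point.

The orbits all of whose blocks have order $\leq j$ form a transitive, locally maximal hyperbolic set. These sets increase with $j$. Hence they lie in a single homoclinic class $H\subset\Sigma$.
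\medskip

\noindent{\it The pressure.} Put $h_0=\frac12\log k$, $\lambda_0=\frac12\log\lambda$ and $p=h_0-t\lambda_0$. For $t\geq2$,
$$\sum_wm_w^{-t}e^{-p|w|}=\lambda^{-t/2}\Big(2\sqrt k+\frac1{\sqrt k}\sum_{j\geq0}(2j+2)^{-t}\Big)<1.$$
Let $\nu$ be an ergodic measure on $H$. Let $\alpha>0$ be the frequency of the times at which a word begins, and $(\pi_w)$ the distribution of that word. Then $\alpha\sum\pi_w|w|=1$. Abramov's formula and Jensen's inequality give
$$F_t(\nu)-p\leq\alpha\sum_w\pi_w\log\frac{m_w^{-t}e^{-p|w|}}{\pi_w}\leq\alpha\log\sum_wm_w^{-t}e^{-p|w|}<0.$$
For $j\geq1$ let $\nu_j$ be the ergodic measure obtained by concatenating independent, uniformly distributed blocks of order $j$. Then $h(\nu_j)=j\log k/(2j+1)\to h_0$ and $\lambda^u(\nu_j)\to\lambda_0$. So $P(t)=p$, and the supremum is not attained.

Finally, \eqref{diss} with $b=1$ gives $h_*\leq\lambda_M/2\leq\frac12\log k+O(1)$. Therefore $h_0>(1-\delta)h_*$ for large $k$.\qed

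\begin{remark}\label{conj}
Let $L_\beta$ be the set of points whose stable and unstable manifolds both contain graphs of radius $\beta$ and Lipschitz constant $\leq1/3$ over their tangent lines. The conjecture in \cite[Sect.1.1]{BLY} implies that, for any $0<\alpha_2<\alpha_1<1$, there is $\beta>0$ such that $\nu(L_\beta)>\alpha_2$ for all ergodic $\nu$ with $h(\nu)\geq\alpha_1\htop(f)$. It is proved there for $\alpha_2>1/2$. It fails for every $\alpha_1<1/2$. Indeed, in the example $\htop(f)\leq\log k+O(1)$, so $h(\nu_j)\geq\alpha_1\htop(f)$ for large $k$ and $j$. We show that $\nu_j(L_\beta)\to0$ for each $\beta$.

By the cone estimate, the unstable manifold of a $\nu_j$-typical point of $V_0$ contains a graph $y=\gamma(u)$, $|u|\leq1/4$, with $|\gamma'|\leq\lambda^{-2j}$. Fix a small $\delta<\beta/3$, then a large $i_0$, and let $i_0\leq i\leq j-i_0$. The arc of this graph on which $|\phi(u)|\leq\delta\lambda^{-i}$ contains the point. Up to a translation and signs, its $f^{i+1}$-image is
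$$u\mapsto\big(\lambda^i(\phi(u)+\gamma(u)),\ \lambda^{-i}u\big).$$
This curve has length at most $3\delta$. It is nearly vertical at $u=0$ and nearly horizontal at its ends. So the image point is not in $L_\beta$. The same argument applies to stable manifolds in the first half of the block. Hence $\nu_j(L_\beta)=O(1/j)$.
\end{remark}

\section*{Appendix: computational proofs}
\subsection*{A1. Proof of Lemma \ref{chart}}
Since $R(x)\leq\varrho(x)$ and $r\geq3$, the first and second derivatives of $\Psi_x$ are $O(R(x))$ on $[-1,1]^2$. So $R(x)^{-1}\exp_x^{-1}\circ\Psi_x$ is uniformly bounded in $C^2$ on a square of uniform size, and its derivative at $0$ is an isometry. It therefore has a uniformly $C^2$-bounded inverse on a ball of uniform size. Since $|\Delta|\leq C$, the map
$$w\mapsto R(fx)^{-1}\exp_{fx}^{-1}f(\exp_x(R(x)w))$$
is also uniformly bounded in $C^2$ on a ball of uniform size. Hence the same is true of $g=(g_1,g_2)=\Psi_{fx}^{-1}\circ f\circ\Psi_x$.

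We have $g(0)=0$. Moreover $g_2(u,0)=0$, because unstable manifolds are invariant. So $D_0g$ is upper triangular, with diagonal entries $\pm\ell(x)$ and $\pm\kappa(x)$. For $|u|,|v|\leq\eta$ we get
$$\partial_ug_1=\pm\ell+O(\eta),\quad\partial_vg_1=O(1),\quad\partial_ug_2=O(|v|),\quad\partial_vg_2=\pm\kappa+O(\eta).$$
Passing to the charts $\Phi$ multiplies these four entries by
$$1,\qquad\eta e^{-Q(x)},\qquad\eta^{-1}e^{Q(fx)},\qquad e^{-q(x)}$$
respectively, and restricts $v$ to $|v|\leq\eta^2e^{-Q(x)}$. As $Q\geq0$ and $|q|\leq C$, both off-diagonal entries become $O(\eta)$.\qed

\subsection*{A2. Proof of Lemma \ref{yomdin}}
We may assume that $Z$ has more than one point, and take the arc $W\supset Z$ minimal. For $x\in Z$, the curvature of $W$ is at most $1/R(x)$, and $w:=|W|\leq R(x)/4$. So $w\leq2\rho$ under either hypothesis. Parametrize $W$ by $\zeta\colon[0,1]\to W$ with constant speed $w$, and extend $\zeta$ along the unstable manifold to $[-1,2]$. Then $|\zeta^{(j)}|\leq w^jR(x)^{1-j}\leq w$ for $1\leq j\leq r$.

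Fix $1\leq i\leq N$ and put $\tau=f^i\circ\zeta$. By the chain rule, $\tau^{(j)}=Df^i\,\zeta^{(j)}+O_N(w^2)$. If $\rho$ is small in terms of $N$, then
$$|\tau'|\geq A^{-N}w,\qquad|\tau^{(j)}|\leq2A^Nw\leq1\quad(1\leq j\leq r).$$
Cut $[0,1]$ into $\lceil8e^{\ep N}\rceil$ equal intervals $I$. Let $p$ be the Taylor polynomial of $\tau'$ of degree $r-2$ at the midpoint of $I$. By \eqref{r}, on the concentric interval $3I$ we have, for $0\leq j\leq r-1$,
$$|I|^j\,|(\tau'-p)^{(j)}|\leq2A^Nw(3|I|/2)^{r-1}\leq A^{-N}w/10.$$
In particular $A^{-N}w/2\leq|p|\leq3A^Nw$ on $I$.

Unless $|p|$ is constant, cut $I$ at the points where $|p|$ is an integer power of $2$. There are at most $CN$ of them, since $|p|^2$ is a polynomial of degree less than $2r$. On each resulting interval $I'$, $|p|$ varies by a factor at most $2$, and so $|\tau'|$ varies by a factor at most $3$. By the equivalence of norms on polynomials of bounded degree, $|I'|^j|p^{(j)}|\leq C\max_{I'}|p|$ on $3I'$. Hence
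$$|I'|^j\,|\tau^{(j+1)}|\leq C\min_{I'}|\tau'|\quad\text{on }3I',\qquad0\leq j\leq r-1.$$
Apply Lemma \ref{scale} to $u\mapsto\tau(u_0+|I'|u)$, where $u_0\in I'$. We conclude that on the arc $W'=\zeta(I')$ the function $J_i$ varies by a factor at most $3$, and
$$\varrho(f^iy)\geq cJ_i(y)|W'|\qquad(y\in Z\cap W').$$

Both properties pass to subarcs. Making the cuts for $i=1,\ldots,N$ simultaneously, we obtain at most $CN^2e^{\ep N}$ arcs $W'$ on which they hold for every $i$. From \eqref{R} and $R(y)\geq|W'|$ we get
$$R(f^Ny)\geq ce^{-\ep N}J_N(y)|W'|\qquad(y\in Z\cap W').$$
Cut each $W'$ into $\lceil12e^{\ep N}/c\rceil$ arcs $W''$ of equal length. For $y\in Z\cap W''$ we have $|f^NW''|\leq3J_N(y)|W''|\leq R(f^Ny)/4$. So $f^N(Z\cap W'')$ is short. The number of pieces is at most $CN^2e^{2\ep N}$, which is less than $e^{3\ep N}$ for large $N$.\qed

\subsection*{A3. Extension of H\'enon maps to the torus}
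The map $f_{a,b}$ is linearly conjugate to $(x,y)\mapsto(p(x)\pm by,x)$, where $p(x)=1-ax^2$. Choose $r_0$ with $|p(x)|\geq(1+b)(|x|+1)$ for $|x|\geq r_0$. All bounded orbits lie in the interior of $[-r_0,r_0]^2$.

Let $\tilde p$ be a smooth even function, equal to $p$ on $[-r_0,r_0]$ and constant near infinity, with $|\tilde p(x)|\geq(1+b)(r_0+1)$ for $|x|\geq r_0$. Put $r_1=\sup|\tilde p|+b(r_0+1)$. Let $\vartheta$ be a diffeomorphism of $\R$ which is the identity on $[-r_0,r_0]$ and near infinity, and which maps $[-r_1,r_1]$ into $[-r_0-1,r_0+1]$. Then
$$(x,y)\mapsto(\tilde p(x)\pm b\vartheta(y),x)$$
extends to a $C^\infty$ diffeomorphism of $\mathbb{RP}^1\times\mathbb{RP}^1$, equal to the H\'enon map on $[-r_0,r_0]^2$. Both $[-r_1,r_1]^2$ and its subset $\{|x|>r_0\}$ are forward invariant. So an orbit which leaves $[-r_0,r_0]^2$ never returns, and the saddles of the H\'enon map acquire no new homoclinic points.\qed

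\end{document}
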